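\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.80]{geometry}
\allowdisplaybreaks[1]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfi}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\gap}{\mathrm{gap}}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotics of mixing times and spectral gaps of\\
non-gradient exclusion processes on discrete tori}
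\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Lambda$ be the discrete torus of side $L$ in any dimension $d\ge1$.
We consider an exclusion process on $\Lambda$ at density $\rho\in(0,1)$, with
arbitrary positive, translation invariant, finite range rates which are reversible
for the Bernoulli measures. Its relaxation time is known to be of order $L^2$,
and its mixing time to be $O(L^2\log L)$. The linearized hydrodynamic equation
predicts the constants. However, such a process is in general non-gradient and
has no duality or monotonicity, and hydrodynamic limits do not reach times of
order $L^2\log L$. In this paper, we prove the prediction. If $D$ is the bulk
diffusion matrix and $\kappa=4\pi^2\min_{k\in\ZZ^d\setminus\{0\}}k\cdot Dk$, then
the spectral gap is asymptotic to $\kappa L^{-2}$, and total variation cutoff
occurs at time $\frac{d}{2\kappa}L^2\log L$. The proof rests on a log-Sobolev
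inequality with a potential function and on a semi-boundedness estimate for
Schr\"odinger operators.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $E$ be a smooth confining function on a Euclidean space whose only critical
point is a nondegenerate minimum, and let $\kappa$ be the least eigenvalue of the
Hessian there. For large $N$, the diffusion generated by
$N^{-1}\Delta-\nabla E\cdot\nabla$ behaves near the minimum like an
Ornstein-Uhlenbeck process with fluctuations of size $N^{-1/2}$. Under suitable
hypotheses, this has two consequences. The spectral gap tends to $\kappa$
(\cite{simon}). Also, the process started from a typical point comes to
equilibrium abruptly at the time $(2\kappa)^{-1}\log N$, when $e^{-\kappa t}$
reaches $N^{-1/2}$ (\cite{bj}). The second phenomenon is called cutoff.

When the dimension is infinite or grows with $N$, the difficulty is to show that
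nothing outside the quadratic approximation matters. For Witten Laplacians on
pinned path groups, Aida \cite{aida} does this as follows. He takes a log-Sobolev
inequality with a potential function, restricts it to a domain with the Dirichlet
boundary condition, and applies the semi-boundedness theorem of Federbush and
Gross (\cite{federbush}, \cite{gross}), also called the NGS bound. This localizes
the problem to a region where approximate eigenfunctions are available.

We apply this idea to conservative particle systems. We consider exclusion
processes with speed change, that is, Kawasaki dynamics reversible for Bernoulli
measures, on a torus with $N=L^d$ sites. The free energy of the density profile
plays the role of $E$, and the flat profile is the minimum. The hydrodynamic
equation is $\partial_tu=\nabla\cdot(D(u)\nabla u)$, where $D$ is given by a
variational formula (\cite{fuy}). Its linearization suggests a value of $\kappa$.
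The problem is whether the chain has cutoff, and whether this $\kappa$ gives its
mixing time and its spectral gap.

Let us recall what is known. The gap is of order $L^{-2}$ (\cite{quastel},
\cite{ly}), and Yau's log-Sobolev inequality \cite{yau} gives mixing in time
$O(L^2\log L)$. See also \cite{morris}. For constant rates, Wilson \cite{wilson}
proved lower bounds of the predicted form and conjectured that they are sharp.
Lacoin proved cutoff on the segment and on the circle (\cite{lacoin1},
\cite{lacoin2}). Systems with reservoirs are treated in \cite{gjmm} and
\cite{salez}, and higher dimensions are the subject of the preprint \cite{chen}.
These cutoff results use the fact that, for constant rates, the mean density
solves a closed linear equation. This fails for general rates, where the current
is not even a discrete gradient. For such non-gradient systems, quantitative
hydrodynamic limits and the decay of local observables in infinite volume have
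been obtained (\cite{fgw}, \cite{gy}). To our knowledge, neither cutoff nor the
constant in the gap has been established for them in any dimension.

Our main theorem settles both questions for all rates in this class and all
dimensions. The proof of cutoff follows two quantities, the amplitude $a$ of
finitely many Fourier modes and the $L^2$ norm of the density of the law. If this
norm is at most $e^{KNa^2}$, an NGS bound shows that the modes follow the linear
heat equation for one more unit of diffusive time, up to an error $\ep a$. The
process then stays in the domain where the amplitude is at most $2a$. On this
domain, a log-Sobolev inequality with a potential function holds with an
arbitrarily small constant. It restores the bound on the $L^2$ norm at the new,
smaller amplitude. We can therefore repeat the step $O(\log N)$ times.

Besides Aida's scheme, we borrow the correctors of Varadhan's non-gradient method
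\cite{varadhan} and the two-scale decomposition of entropy (\cite{ly},
\cite{govw}). Superexponential estimates at moderate deviation scales appear in
\cite{gq}, and entropy methods were used for cutoff in \cite{gjmm}.

The paper is arranged in the following way. In Section 2, we state the main
theorem, recall the results we quote, and prove the log-Sobolev inequality with a
potential function. In Section 3, we construct approximate eigenfunctions and
bound their remainders. In Section 4, we carry out one step of the iteration. In
Section 5, we prove the main theorem. A compactness lemma needed for the gap is
proved in the Appendix.

\section{Preliminaries and statement of the main result}

\subsection{Exclusion processes with speed change}

Let $\Lambda=\ZZ^d/L\ZZ^d$ and $N=L^d$. The bond $b=(x,j)$ joins $x$ and $x+e_j$.
For a configuration $\eta$ of zeros and ones, $\eta^b$ is obtained by exchanging
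the values at the two ends of $b$. We write $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$
and $\tau_xf(\eta)=f(\eta_{x+\cdot})$. A function on $\{0,1\}^{\ZZ^d}$ is local if
it depends on finitely many coordinates. For large $L$, it is also a function on
$\{0,1\}^\Lambda$.

We fix local functions $c_1,\ldots,c_d$ such that
\begin{align*}
c_j\ge c_->0,\qquad c_j(\eta^{(0,j)})=c_j(\eta),
\end{align*}
and put $c_{(x,j)}=\tau_xc_j$. Let $n=n_L$ satisfy $\rho_L:=n/N\to\rho\in(0,1)$.
Put $\chi=\rho(1-\rho)$ and $\chi_L=\rho_L(1-\rho_L)$. Let $\Omega$ be the set of
configurations on $\Lambda$ with $n$ particles, and let $\nu$ be the uniform
probability measure on $\Omega$. Norms $\|\cdot\|_p$ refer to $\nu$. We use the
diffusive time scale, so that the generator and the Dirichlet form are
\begin{align*}
\LL f=L^2\sum_bc_b\nabla_bf,\qquad
\E(g)=\frac{L^2}{2}\sum_b\int c_b|\nabla_bg|^2d\nu .
\end{align*}
The semigroup $P_t=e^{t\LL}$ is symmetric in $L^2(\nu)$. We denote the process by
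$\eta(t)$, and its law with an initial measure $\pi$ by $\PP_\pi$. Let $\gap_L$ be
the least nonzero eigenvalue of $-\LL$, and define
\begin{align*}
\TV_L(t)=\max_{\eta\in\Omega}\|P_t(\eta,\cdot)-\nu\|_{\TV},\qquad
H_L(t)=\max_{\eta\in\Omega}H(P_t(\eta,\cdot)\,|\,\nu),
\end{align*}
where $H$ is the relative entropy. Both functions are nonincreasing. The Fourier
modes are
\begin{align*}
m_k(\eta)=\frac1N\sum_{x\in\Lambda}G_k(x)(\eta_x-\rho_L),\qquad
G_k(x)=e^{2\pi\ii k\cdot x/L},\quad k\in\ZZ^d .
\end{align*}
Note that $m_0=0$ on $\Omega$. The letters $C$ and $\alpha$ denote positive
constants which may change from line to line. They, and the constants in
$O(\cdot)$, may depend on previously fixed data but not on $L$ or $\eta$.

\subsection{Diffusion matrix and main theorem}

A \emph{form} is a family of functions $(\omega_b)$, indexed by the bonds of
$\ZZ^d$ or of $\Lambda$, such that $\omega_b(\eta^b)=-\omega_b(\eta)$. It is
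\emph{stationary} if $\omega_{(x,j)}=\tau_x\omega_j$ for some
$\omega_1,\ldots,\omega_d$. Let $\mu_\rho$ be the Bernoulli measure of density
$\rho$ on $\{0,1\}^{\ZZ^d}$. Let $\HH$ be the Hilbert space of real, square
integrable, stationary forms on $\ZZ^d$, with the inner product
$\langle\omega,\omega'\rangle=\sum_j\mu_\rho[\omega_j\omega_j']$. If
$\omega\in\HH$, then $c\omega=(c_j\omega_j)_j\in\HH$. For $q\in\RR^d$ and a real
local function $F$, we define $\af^q,\partial F\in\HH$ by
\begin{align*}
\af^q_j=q_j(\eta_0-\eta_{e_j}),\qquad
(\partial F)_j=\sum_{x\in\ZZ^d}\nabla_{(0,j)}\tau_xF .
\end{align*}
Let $\HH_0$ be the closure of the set of all $\partial F$. We have
$\langle\af^q,\af^{q'}\rangle=2\chi\,q\cdot q'$. By translation invariance,
\[
\langle\af^q,\partial F\rangle
=-2\sum_jq_j\sum_x\mu_\rho[(\eta_0-\eta_{e_j})\tau_xF]=0 .
\]

\begin{dfi}
The diffusion matrix $D=D(\rho)$ is the symmetric matrix given by
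\begin{align}
q\cdot Dq=\frac1{2\chi}\inf_F\langle c(\af^q+\partial F),\af^q+\partial F\rangle .
\label{D}
\end{align}
We put $\kappa_k=4\pi^2k\cdot Dk$ and
$\kappa=\min_{k\in\ZZ^d\setminus\{0\}}\kappa_k$.
\end{dfi}

Since $\af^q\perp\HH_0$, we have $D\ge c_-I$, and hence $\kappa>0$. We can now
state the result.

\begin{thm}\label{main}
Let $t_L=(2\kappa)^{-1}\log N$. As $L\to\infty$, the following hold.
\begin{enumerate}
\item[$(1)$] $\TV_L(st_L)\to1$ if $0<s<1$, and $\TV_L(st_L)\to0$ if $s>1$.
\item[$(2)$] $H_L(st_L)=N^{1-s+o(1)}$ if $0<s<1$, and $H_L(st_L)\to0$ if $s>1$.
\item[$(3)$] $\gap_L\to\kappa$.
\end{enumerate}
\end{thm}

\begin{rem}
(1) Without the factor $L^2$ in the generator, the gap is asymptotic to
$\kappa L^{-2}$. The mixing time, at any level in $(0,1)$, is asymptotic to
$\frac d{2\kappa}L^2\log L$.

\noindent
(2) If $c_j\equiv1$, then $D=I$ and the mixing time is asymptotic to
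$\frac d{8\pi^2}L^2\log L$. For $d=1$, this agrees with \cite{lacoin2}. We claim
no priority for constant rates. A simple non-gradient example is
$c_j=1+\eta_{-e_j}\eta_{2e_j}$.

\noindent
(3) We do not determine the width of the cutoff window. The densities $0$ and
$1$, and dynamics reversible for interacting Gibbs measures, are not covered.
\end{rem}

\subsection{Preliminaries from the theory of lattice gases}

We write $\Ent_\pi(f)=\pi[f\log f]-\pi[f]\log\pi[f]$. Apart from classical facts,
we quote two theorems.

\begin{thm}[\cite{yau}]\label{yau}
There is $C=C(d)$ with the following property. Let $Q\subset\ZZ^d$ be a cube of
side $\ell$, and let $\pi$ be the uniform measure on the configurations in $Q$
with any given number of particles. Then
$\Ent_\pi(g^2)\le C\ell^2\sum_{b\subset Q}\pi[(\nabla_bg)^2]$ for all $g$.
\end{thm}

Taking $\ell=L$, we get a constant $C_0$, independent of $L$, such that
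\begin{align}
\Ent_\nu(g^2)\le C_0\E(g).\label{lsi}
\end{align}

A form $\omega\in\HH$ is \emph{closed} if the following holds for
$\mu_\rho$-almost every $\eta^0$. For every finite sequence
$\eta^{l+1}=(\eta^l)^{b_l}$ $(0\le l<r)$ with $\eta^r=\eta^0$, we have
$\sum_l\omega_{b_l}(\eta^l)=0$. The next result is Varadhan's characterization of
closed forms. For the present model it is proved in \cite[Section 4]{fuy}. See
also \cite[Appendix 3]{kl}.

\begin{thm}\label{closed}
Every closed $\omega\in\HH$ belongs to $\HH_0\oplus\{\af^q~|~q\in\RR^d\}$.
\end{thm}

Let $\mu$ be the Bernoulli measure of density $\rho_L$ on $\{0,1\}^\Lambda$. Since
$n$ is the mode of the number of particles, $\mu(\Omega)\ge(N+1)^{-1}$. Hence
$\nu\le(N+1)\mu$. Part (2) of the next lemma is the NGS bound in the form we need.

\begin{lem}\label{ngs}
Let $h$ be a real local function, let $u_x\in[-1,1]$, and put
$U=\sum_xu_x(\tau_xh-\mu[h])$. The following hold with constants independent of
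$(u_x)$.
\begin{enumerate}
\item[$(1)$] $\nu(|U|\ge Nu)\le2(N+1)e^{-\alpha Nu^2}$ for $u>0$, and
$\|U\|_p\le C_p\sqrt{N\log N}$ for $p<\infty$.
\item[$(2)$] For $z>0$ and real $g$ with $\|g\|_2=1$,
\[
\int Ug^2d\nu\le z^{-1}\bigl(C_0\E(g)+\log(N+1)\bigr)+CzN .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Changing one coordinate changes $U$ by a bounded amount. The Azuma-Hoeffding
inequality gives $\mu[e^{zU}]\le e^{Cz^2N}$, and so
$\nu[e^{zU}]\le(N+1)e^{Cz^2N}$ for all real $z$. This implies (1). For (2), we
combine (\ref{lsi}) with the entropy inequality
$\int zUg^2d\nu\le\Ent_\nu(g^2)+\log\nu[e^{zU}]$.
\end{proof}

\subsection{A log-Sobolev inequality with a potential function}

For an integer $k_0\ge1$, let $\KK=\{k\in\ZZ^d~|~0<|k|_\infty\le k_0\}$. We write
$m=(m_k)_{k\in\KK}$ and $|m|^2=\sum_{k\in\KK}|m_k|^2$. It is essential below that
the coefficient $C_1$ does not depend on $\gamma$.

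\begin{pro}\label{potential}
Let $C_1=3/\chi$ and $\gamma>0$. If $k_0$ is large enough, then there is
$C_\gamma$ such that, for all large $L$ and all real $g$,
\begin{align*}
\Ent_\nu(g^2)\le\gamma\E(g)+\int\bigl(C_1N|m|^2+C_\gamma\log N\bigr)g^2d\nu .
\end{align*}
\end{pro}

\begin{proof}
Assume $\|g\|_2=1$. Let $P=g^2\nu$, regarded as a measure on $\{0,1\}^\Lambda$,
and let $f=dP/d\mu$. Then $\Ent_\nu(g^2)\le H(P|\mu)$ and
$\mu[(\nabla_b\sqrt f)^2]\le\|\nabla_bg\|_2^2$. Fix an integer $M\ge2$. Put
$\ell=\lceil L/M\rceil$, $Q=\{0,\ldots,\ell-1\}^d$ and $Q_x=x+Q$. We write
$\Ent_{Q_x}$ for the entropy with respect to $\mu$ in the variables of $Q_x$, the
others being frozen.

We first recall Shearer's inequality
\begin{align}
H(P|\mu)\le\ell^{-d}\sum_x\mu[\Ent_{Q_x}f].\label{shearer}
\end{align}
To prove it, order the sites. For $y\notin A$, let $H(y|A)$ be the $P$-average of
the relative entropy of the conditional law of $\eta_y$ given $\eta_A$, with
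respect to the Bernoulli law. By convexity, it increases with $A$. The chain rule
gives
\[
H(P|\mu)=\sum_yH(y\,|\,\{y'<y\}),\qquad
\mu[\Ent_{Q_x}f]=\sum_{y\in Q_x}H(y\,|\,Q_x^\complement\cup\{y'<y\}).
\]
Each site lies in $\ell^d$ of the cubes, and (\ref{shearer}) follows.

In $Q_x$, we condition on the particle density $\bar\eta_x$ of that cube.
Theorem~\ref{yau} bounds the conditional entropy. Let $p(\cdot)$ be the law of
$\bar\eta_x$ under $\mu$. The normalized conditional expectation of $f$ is at most
$1/p(\bar\eta_x)$, so its entropy contributes at most
$P[-\log p(\bar\eta_x)]$. The usual lower bound on binomial probabilities gives
\[
-\log p(u)\le\ell^d\chi_L^{-1}(u-\rho_L)^2+\log(\ell^d+1).
\]
Summing over $x$, we obtain
\begin{align}
H(P|\mu)\le CM^{-2}\E(g)
+\chi_L^{-1}P\Bigl[\sum_x(\bar\eta_x-\rho_L)^2\Bigr]+M^d\log(N+1),
\label{twoscale}
\end{align}
where $C$ does not depend on $M$. We fix $M$ so that $2CM^{-2}\le\gamma$.

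Let $k$ run through the dual torus, with representatives $|k|_\infty\le L/2$.
Parseval's identity gives $\sum_x(\bar\eta_x-\rho_L)^2=N\sum_kw_k|m_k|^2$, where
\begin{align}
w_k=\Bigl|\ell^{-d}\sum_{y\in Q}G_k(y)\Bigr|^2
\le\min\Bigl\{1,\frac{M^2}{4|k|_\infty^2}\Bigr\},\qquad
\sum_kw_k=N\ell^{-d}\le M^d.\label{wk}
\end{align}
On $\Omega$, this sum is at most $N|m|^2+(\xi,A\xi)$. Here $\xi=\eta-\rho_L$, and
$A$ is the Fourier multiplier with symbol $w_k1_{\{|k|_\infty>k_0\}}$. Put
$z=2/\chi_L$, and take $k_0$ so large that $z\|A\|\le1$ for all large $L$. Let $X$
be a standard Gaussian vector in $\RR^\Lambda$. Hoeffding's bound
$\mu[e^{(v,\xi)}]\le e^{|v|^2/8}$ gives
\[
\mu[e^{z(\xi,A\xi)}]=\mathbb E\,\mu[e^{\sqrt{2z}(A^{1/2}X,\xi)}]
\le\mathbb E\,e^{z(X,AX)/4}=\det(I-zA/2)^{-1/2}\le e^{zM^d/2}.
\]
By the entropy inequality, $\chi_L^{-1}P[(\xi,A\xi)]\le\frac12H(P|\mu)+zM^d/4$.
We insert this in (\ref{twoscale}) and absorb $\frac12H(P|\mu)$ into the left
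side. Since $2/\chi_L\le C_1$ for large $L$, the proof is complete.
\end{proof}

For $\D\subset\Omega$, let $P^\D_t$ be the semigroup of the process killed on
leaving $\D$.

\begin{lem}\label{killed}
Let $\gamma>0$ and $v\ge0$. Suppose that
$\Ent_\nu(g^2)\le\gamma\E(g)+v\|g\|_2^2$ for all $g$ vanishing outside $\D$. Let
$f\ge0$ vanish outside $\D$, with $\|f\|_1\le1$ and $\|f\|_2\le e^h$, $h\ge0$.
Then
\[
\|P_t^\D f\|_2\le\exp\bigl(2e^{-4t/\gamma}h+v/2\bigr).
\]
\end{lem}

\begin{proof}
This is Gross's argument \cite{gross}. Let $f_r=P^\D_rf$ and
$p=p(r)=1+e^{4(r-t)/\gamma}$, so that $p'=4(p-1)/\gamma$. We use the
Stroock-Varopoulos inequality $\E(f_r,f_r^{p-1})\ge4(p-1)p^{-2}\E(f_r^{p/2})$. It
gives
\[
\frac d{dr}\log\|f_r\|_{p}
\le\frac{p'}{p^2}\,
\frac{\Ent_\nu(f_r^p)-\gamma\E(f_r^{p/2})}{\|f_r\|_p^p}\le\frac{p'}{p^2}v .
\]
Hence $\|f_t\|_2\le e^{v/2}\|f\|_{p(0)}$. Interpolation between $L^1$ and $L^2$
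gives $\|f\|_{p(0)}\le e^{2(p(0)-1)h}$.
\end{proof}

\section{Correctors and approximate eigenfunctions}

A \emph{cycle} is a real form $\sigma$ on $\ZZ^d$ such that each $\sigma_b$ is
local, only finitely many $\sigma_b$ are nonzero, and $\sum_b\sigma_b=0$
identically. Cycles form a vector space. To a cycle we associate
$\bar\sigma\in\HH$ by $\bar\sigma_j=\sum_x\tau_{-x}\sigma_{(x,j)}$.

\begin{lem}\label{flux}
For $q\in\RR^d$ and $\theta>0$, there are a local function $F$ and a cycle
$\sigma$ such that
\[
\psi:=c(\af^q+\partial F)-\af^{Dq}-\bar\sigma
\quad\text{satisfies}\quad\langle\psi,\psi\rangle\le\theta^2 .
\]
\end{lem}

\begin{proof}
Let $\omega^q\in\af^q+\HH_0$ attain the infimum in (\ref{D}). It is linear in $q$,
and $c\omega^q\perp\HH_0$. Thus
\[
\langle c\omega^q,\af^{q'}\rangle=\langle c\omega^q,\omega^{q'}\rangle
=2\chi\,q'\cdot Dq=\langle\af^{Dq},\af^{q'}\rangle .
\]
By Theorem~\ref{closed}, $c\omega^q-\af^{Dq}$ is orthogonal to all closed forms.

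We claim that any $\omega\in\HH$ which is orthogonal to every $\bar\sigma$ is
closed. Let $\eta^0,\ldots,\eta^r=\eta^0$ be configurations on a cube $Q$, with
$\eta^{l+1}=(\eta^l)^{b_l}$ and $b_l\subset Q$. Let $\varphi$ be a local function
of the sites outside $Q$. Then
\[
\sigma_b=\varphi\sum_{l:\,b_l=b}
\bigl(1_{\{\eta|_Q=\eta^l\}}-1_{\{\eta|_Q=\eta^{l+1}\}}\bigr)
\]
is a cycle. All $\eta^l$ have the same probability, and therefore
\[
0=\langle\omega,\bar\sigma\rangle=\sum_b\mu_\rho[\omega_b\sigma_b]
=2\mu_\rho(\eta|_Q=\eta^0)\,
\mu_\rho\Bigl[\varphi\sum_l\omega_{b_l}(\eta^l,\eta|_{Q^\complement})\Bigr].
\]
Since $\varphi$ is arbitrary and there are countably many such sequences, the
claim follows.

Consequently, $c\omega^q-\af^{Dq}$ lies in the closure of the set of all
$\bar\sigma$. It remains to approximate $\omega^q$ by $\af^q+\partial F$.
\end{proof}

Fix $k\ne0$, and put $q=2\pi k$ and $G=G_k$. For a local function $F$, define
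\begin{align*}
\Phi=m_k+\Psi,\qquad\Psi=\frac{\ii}{NL}\sum_xG(x)\tau_xF .
\end{align*}
We have $G(x+e_j)-G(x)=\ii q_jG(x)/L+O(L^{-2})$, and $G(y)=G(x)+O(L^{-1})$ when
$y-x$ is bounded. Hence, for $b=(x,j)$,
\begin{align}
\nabla_b\Phi=\frac{\ii}{NL}G(x)\tau_x(\af^q+\partial F)_j
+O\Bigl(\frac1{NL^2}\Bigr).\label{gradPhi}
\end{align}

\begin{lem}[Approximate eigenfunctions]\label{approx}
Let $\theta>0$, and let $F,\psi$ be as in Lemma~$\ref{flux}$. For large $L$, there
is a form $\omega$ on $\Lambda$ such that
\begin{align*}
\LL\Phi=-\kappa_km_k+R,\qquad R=\frac1N\sum_b\omega_b,\qquad
\omega_{(x,j)}=\ii LG(x)\tau_x\psi_j+O(1).
\end{align*}
\end{lem}

\begin{proof}
The error in (\ref{gradPhi}) is a difference of forms, so it is a form. Thus
\[
N\LL\Phi=\ii L\sum_{x,j}G(x)\tau_x(\af^{Dq}+\bar\sigma+\psi)_j+\sum_br_b,
\]
where $r$ is a form with $r_b=O(1)$. Since $\sum_b\sigma_b=0$, the term containing
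$\bar\sigma$ equals
\[
\ii\sum_{y\in\Lambda}\sum_{x,j}L\bigl(G(y+x)-G(y)\bigr)\tau_y\sigma_{(x,j)} .
\]
Each summand is bounded and changes sign under the exchange along $(y+x,j)$. Each
bond receives boundedly many summands, so this term can be included in $r$. By
summation by parts, the term containing $\af^{Dq}$ equals
\[
X:=\ii\sum_j(Dq)_jL(1-e^{-\ii q_j/L})\,Nm_k=-y_L\kappa_kNm_k,\qquad
y_L=1+O(L^{-1}).
\]
Hence $X=-\kappa_kNm_k+(1-y_L^{-1})X$. By the original expression for $X$, the
last term can also be included in $r$.
\end{proof}

The remainder $R$ is not small pointwise, but it is small as a perturbation of
$-\LL$.

\begin{pro}[Semi-boundedness]\label{semibound}
Let $C_2=4/c_-$, and let $R'$ be the real or the imaginary part of $R$. There is
$z_\theta>0$ such that, for all large $L$, all $|z|\le z_\theta$ and all real $g$,
\[
\E(g)-zN\int R'g^2d\nu\ge-C_2\theta^2z^2N\|g\|_2^2 .
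\]
\end{pro}

\begin{proof}
Assume $\|g\|_2=1$. The measure $\nu$ and the function $|\omega_b|$ are invariant
under $\eta\mapsto\eta^b$. Hence
\[
\Bigl|\int\omega_bg^2d\nu\Bigr|
=\frac12\Bigl|\int\omega_b\nabla_b(g^2)d\nu\Bigr|
\le\|\nabla_bg\|_2\|\omega_bg\|_2 .
\]
The Schwarz inequality gives
\[
N\Bigl|\int Rg^2d\nu\Bigr|\le\Bigl(\frac{2\E(g)}{c_-}\Bigr)^{1/2}
\Bigl(L^{-2}\int\sum_b|\omega_b|^2g^2d\nu\Bigr)^{1/2}.
\]
Let $h=\sum_j\psi_j^2$. Then $L^{-2}\sum_b|\omega_b|^2\le2\sum_x\tau_xh+o(N)$, and
$\mu[h]\to\langle\psi,\psi\rangle\le\theta^2$. We apply Lemma~\ref{ngs} (2) with
its parameter fixed and sufficiently small. For large $L$, it gives
\[
L^{-2}\int\sum_b|\omega_b|^2g^2d\nu\le4\theta^2N+C\E(g).
\]
Therefore
$N|\int Rg^2d\nu|\le\theta(8N\E(g)/c_-)^{1/2}+C_\theta\E(g)$. Take
$z_\theta=(2C_\theta)^{-1}$, and use
$|z|\theta(8N\E(g)/c_-)^{1/2}\le\frac12\E(g)+C_2\theta^2z^2N$.
\end{proof}

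\section{Exponential estimates along the process}

Let $S_t$ be the linearized flow, $(S_tm)_k=e^{-\kappa_kt}m_k$. We write
$m(t)=m(\eta(t))$.

\begin{pro}\label{linear}
Fix $k_0\ge1$, $K>0$, $\ep\in(0,1)$ and $\beta\in(0,1/2)$. There are
$\delta\in(0,1)$ and $\alpha>0$ such that the following holds for all large $L$.
If $N^{-1/2+\beta}\le a\le\delta$, and if $f\ge0$ satisfies $\|f\|_1\le1$ and
$\|f\|_2\le e^{KNa^2}$, then
\[
\PP_{f\nu}\Bigl(\sup_{0\le t\le1}|m(t)-S_tm(0)|>\ep a\Bigr)\le e^{-\alpha Na^2}.
\]
\end{pro}

\begin{proof}
Put $u=\ep a/(12|\KK|)$. Choose $\theta>0$, independent of $a$ and $L$, such that
$u^2/(4C_2\theta^2)\ge(2K+3)a^2$. Fix $k\in\KK$ and take $\Phi$ from
Lemma~\ref{approx}. Let $M_t$ be the Dynkin martingale of $\Phi$. Then
\begin{align*}
m_k(t)&=m_k(0)-\kappa_k\int_0^tm_k(r)dr+Y_t,\\
Y_t&=\int_0^tR(\eta(r))dr+M_t-\Psi(\eta(t))+\Psi(\eta(0)).
\end{align*}
Solving this linear equation, we get
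$|m_k(t)-e^{-\kappa_kt}m_k(0)|\le2\sup_{r\le t}|Y_r|$. Consider the events
\[
B_1=\Bigl\{\sup_{t\le1}\Bigl|\int_0^tR\,dr\Bigr|>3u\Bigr\},\quad
B_2=\Bigl\{\sup_{t\le1}|\Psi(\eta(t))|>u\Bigr\},\quad
B_3=\Bigl\{\sup_{t\le1}|M_t|>u\Bigr\}.
\]
Outside their union, the error in the $k$-th mode is at most $12u=\ep a/|\KK|$.
So it suffices to bound these three events. Since $Na^2\ge N^{2\beta}$, powers of
$N$ can be absorbed into the exponentials below.

By the Feynman-Kac formula and Proposition~\ref{semibound}, for $t\le1$ and
$|z|\le z_\theta$,
\[
\mathbb E_\nu\exp\Bigl(zN\int_0^tR'dr\Bigr)\le e^{C_2\theta^2z^2N}.
\]
We take $z=\pm u/(2C_2\theta^2)$, which is allowed if $\delta$ is small. This gives
\[
\PP_\nu\Bigl(\Bigl|\int_0^tR'dr\Bigr|>u\Bigr)\le2e^{-(2K+3)Na^2}.
\]
We use this at the times $t\in N^{-2}\ZZ\cap[0,1]$. Between two such times the
integral changes by $O(N^{-1})=o(u)$, because $R=O(L)$. Hence
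$\PP_\nu(B_1)\le4(N^2+1)e^{-(2K+3)Na^2}$.

Since $\sum_xG(x)=0$, Lemma~\ref{ngs} (1) gives
$\nu(|\Psi|>u)\le CNe^{-\alpha NL^2u^2}$. For the stationary process, the expected
number of jumps into a set $A$ before time $1$ is at most $CNL^2\nu(A)$. Thus
$\PP_\nu(B_2)\le CN^2L^2e^{-\alpha NL^2u^2}$. For large $L$, we conclude that
$\PP_\nu(B_1\cup B_2)\le e^{-(2K+2)Na^2}$. By the Schwarz inequality,
\[
\PP_{f\nu}(B_1\cup B_2)\le\|f\|_2\,\PP_\nu(B_1\cup B_2)^{1/2}\le e^{-Na^2}.
\]

Finally, by (\ref{gradPhi}), the jumps of $M$ are $O((NL)^{-1})$, and the total
jump rate is $O(NL^2)$. So $\exp(z\,\mathrm{Re}\,M_t-Cz^2t/N)$ is a supermartingale
for $|z|\le N$, and the same holds for the imaginary part. The maximal inequality,
with $z$ a small multiple of $\pm Nu$, gives $\PP(B_3)\le4e^{-\alpha Nu^2}$ from
every starting point.
\end{proof}

We now fix the constants for the iteration. Put
\begin{align}
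\vartheta=e^{-\kappa}/6,\qquad K=5C_1/\vartheta^2,\label{constants}
\end{align}
and define $\gamma$ by $2e^{-4/\gamma}=\vartheta^2/2$. Take $k_0$ so large that
Proposition~\ref{potential} holds with this $\gamma$, and that $\KK$ contains
every $k$ with $\kappa_k=\kappa$. None of these choices depends on $\ep$ or
$\beta$.

\begin{dfi}
A function $f\ge0$ on $\Omega$ is \emph{$a$-admissible} if $\|f\|_1\le1$,
$\|f\|_2\le e^{KNa^2}$, and $f=0$ on $\{|m|>a\}$.
\end{dfi}

\begin{lem}[One step]\label{step}
Let $\ep,\beta,\delta,\alpha$ be as in Proposition~$\ref{linear}$, and let $L$ be
large. Let $f$ be $a$-admissible, with $N^{-1/2+\beta}\le a\le\delta$. Then there
is a function $Tf$ with the following properties.
\begin{enumerate}
\item[$(1)$] $0\le Tf\le P_1f$ and $\|Tf\|_1\ge\|f\|_1-e^{-\alpha Na^2}$.
\item[$(2)$] If $Tf(\eta')>0$, then $|m(\eta')-S_1m(\eta)|\le\ep a$ for some
$\eta$ with $f(\eta)>0$.
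\item[$(3)$] $\|Tf\|_2\le e^{KN(\vartheta a)^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal G=\{\sup_{t\le1}|m(t)-S_tm(0)|\le\ep a\}$. We define $Tf$ as the
density of the measure $\PP_{f\nu}(\{\eta(1)\in\cdot\}\cap\mathcal G)$ with respect
to $\nu$. Then (2) is clear, and (1) follows from reversibility and
Proposition~\ref{linear}.

On $\mathcal G$, the process stays in $\D=\{|m|\le2a\}$. Hence $Tf\le P_1^\D f$.
By Proposition~\ref{potential}, the hypothesis of Lemma~\ref{killed} holds with
$v=5C_1Na^2$, since $\log N=o(Na^2)$. Therefore
\[
\log\|Tf\|_2\le2e^{-4/\gamma}KNa^2+\tfrac52C_1Na^2=K\vartheta^2Na^2.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

\subsection{Cutoff}

Fix $s\in(0,1)$ and put $\beta=(1-s)/4$. Let $\kappa''$ be the least value of
$\kappa_k$ which is larger than $\kappa$. Let $\ep>0$ be so small that
\begin{align}
e^{-\kappa}+\ep<1,\qquad6\ep\le e^{-\kappa}-e^{-\kappa''}.\label{epsilon}
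\end{align}
Take $\delta$ from Proposition~\ref{linear}. We may assume
$\delta<\frac12\min(\rho,1-\rho)$. By Lemma~\ref{ngs} (1),
\begin{align}
\nu(|m|\ge u)\le CNe^{-\alpha Nu^2}\qquad(u>0).\label{tail}
\end{align}

\begin{proof}[Proof of the upper bounds in Theorem~$\ref{main}$ $(1)$, $(2)$]
Let $f$ be the density of a point mass, so that $\|f\|_2\le e^N$. By (\ref{lsi})
and Lemma~\ref{killed} with $\D=\Omega$,
\[
\|P_tf\|_2\le\exp(2e^{-4t/C_0}N).
\]
We combine this with (\ref{tail}) and the Schwarz inequality. It follows that, for
some $t_0$ independent of $L$ and of the starting point, the function
$f_0=1_{\{|m|\le\delta\}}P_{t_0}f$ is $\delta$-admissible and has mass at least
$1-e^{-\alpha N}$.

Put $a_l=\delta(e^{-\kappa}+\ep)^l$ and $J=\lfloor st_L-t_0\rfloor$. For $l\le J$
and large $L$, we have $a_l\ge\delta N^{-s/2}\ge N^{-1/2+\beta}$. Suppose that
$f_l$ is $a_l$-admissible, and put $f_{l+1}=Tf_l$. By Lemma~\ref{step} (2),
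$f_{l+1}$ vanishes where $|m|>a_{l+1}$. By Lemma~\ref{step} (3) and
$a_{l+1}\ge\vartheta a_l$, it is $a_{l+1}$-admissible.

Thus the law at time $t_0+J$ is the sum of $f_J\nu$ and a positive measure of mass
\[
p\le e^{-\alpha N}+Je^{-\alpha N^{2\beta}}.
\]
We use the convexity of entropy, the bound $\log|\Omega|\le N$, and the inequality
$H(\bar f\nu|\nu)\le\log\|\bar f\|_2^2$ for probability densities $\bar f$. They
give
\[
H_L(st_L)\le H_L(t_0+J)\le2KNa_J^2+o(1)\le CN^{1-s+\ep e^\kappa/\kappa}.
\]
Since $\ep$ is arbitrarily small, $H_L(st_L)\le N^{1-s+o(1)}$.

Now let $s'>1$. By (\ref{lsi}), the relative entropy decays at least at the rate
$4/C_0$. Hence
\[
H_L(s't_L)\le N^{1-s+o(1)}N^{-2(s'-s)/(\kappa C_0)}.
\]
This tends to $0$ if $s$ is close enough to $1$. Pinsker's inequality gives
$\TV_L(s't_L)\to0$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~$\ref{main}$ $(1)$, $(2)$]
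Write $m=(m',m'')$, where $m'$ consists of the modes with $\kappa_k=\kappa$. Put
\[
\lambda=e^{-\kappa}-3\ep,\qquad r_l=\lambda^l\delta/3,\qquad J=\lceil st_L\rceil .
\]
By (\ref{epsilon}), $\lambda\ge e^{-\kappa}/2$. We have
$r_J\ge\alpha N^{-s/2-C\ep}$, where $C$ depends only on $\kappa$. So, if $\ep$ is
small, $r_J\ge N^{-1/2+\beta}$ for large $L$. Define
\[
A_l(a)=\{\eta\in\Omega~|~a/2<|m|\le a,\ |m''|\le|m'|,\ |m'|\ge r_l\}.
\]
On this set, $|m'|\ge a/3$.

We first construct an initial law. Take $k$ with $\kappa_k=\kappa$. Let
$\tilde\mu$ be the product measure with densities
$\rho_L+\delta\cos(2\pi k\cdot x/L)$. The mean number of particles is the integer
$n$. It is therefore a mode of that number (\cite{darroch}), and
$\tilde\mu(\Omega)\ge(N+1)^{-1}$. The mean $\bar m$ of $m$ has the entries
$\delta/2$ at $\pm k$ and $0$ elsewhere. By Hoeffding's inequality,
$\tilde\mu(|m-\bar m|>\delta/10)\le Ce^{-\alpha N}$. Hence
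$\tilde\mu(A_0(\delta))\ge(2N)^{-1}$ for large $L$. Let $f_0$ be the density of
$\tilde\mu(\,\cdot\,|A_0(\delta))$ with respect to $\nu$. Then
\[
\|f_0\|_2^2\le4N^2\int\Bigl(\frac{d\tilde\mu}{d\mu}\Bigr)^2d\mu
\le4N^2e^{N\delta^2/\chi_L}\le e^{2KN\delta^2}.
\]
So $f_0$ is $\delta$-admissible and is supported in $A_0(\delta)$.

Next, let $l<J$ and $a\le\delta$. Suppose that $f\ne0$ is $a$-admissible and is
supported in $A_l(a)$. Then $a\ge r_l\ge N^{-1/2+\beta}$, so Lemma~\ref{step}
applies. For $\eta,\eta'$ as in part (2) of that lemma, we have
$\ep a\le3\ep|m'(\eta)|$. With (\ref{epsilon}), this gives
\begin{align*}
&|m'(\eta')|\ge\lambda|m'(\eta)|\ge r_{l+1},\qquad
|m''(\eta')|\le(e^{-\kappa''}+3\ep)|m'(\eta)|\le|m'(\eta')|,\\
&\vartheta a\le\lambda a/3\le|m(\eta')|\le(e^{-\kappa}+\ep)a\le a .
\end{align*}
Thus $Tf$ is supported in the disjoint union of the sets $A_{l+1}(2^{-i}a)$ with
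$\vartheta\le2^{-i}\le1$. There are at most $B=1+\log_2(1/\vartheta)$ of them. By
Lemma~\ref{step} (3), the restriction of $Tf$ to $A_{l+1}(2^{-i}a)$ is
$2^{-i}a$-admissible.

We start from $f_0$ and apply this procedure $J$ times, separately to each piece.
There are never more than $B^J=N^{O(1)}$ pieces. So the total mass lost is at most
$JB^Je^{-\alpha N^{2\beta}}$, which tends to $0$. The sum of the final pieces is
at most $P_Jf_0$, and it is supported in $A=\{|m|\ge r_J\}$. Hence the measure
$\pi=(P_Jf_0)\nu$ satisfies $\pi(A)\to1$. On the other hand,
$\nu(A)\le CNe^{-\alpha Nr_J^2}\to0$ by (\ref{tail}). By convexity and
monotonicity in time,
\begin{align*}
\TV_L(st_L)&\ge\pi(A)-\nu(A)\to1,\\
H_L(st_L)&\ge H(\pi|\nu)\ge\pi(A)\log\frac1{\nu(A)}-\log2\ge\alpha N^{1-s-2C\ep}.
\end{align*}
Since $\ep$ is arbitrarily small, the proof is complete.
\end{proof}

\subsection{Spectral gap}

Put $\zeta_k=\sqrt Nm_k$ for $k\ne0$. By Hoeffding's inequality for sampling
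without replacement (\cite{hoeffding}), $\|\zeta_k\|_p$ is bounded in $L$ for each
$p<\infty$. The following lemma is proved in the Appendix. It holds along any
sequence $L\to\infty$.

\begin{lem}\label{compact}
Let $\phi=\phi_L$ be real functions with $\|\phi\|_2\le1$ and $\E(\phi)\le C$.
Suppose that
\begin{align}
\int\phi\,\zeta_{k_1}\cdots\zeta_{k_r}\,d\nu\to0
\quad\text{for all $r\ge0$ and $k_1,\ldots,k_r\in\ZZ^d\setminus\{0\}$}.
\label{moments}
\end{align}
Then $\|\phi\|_2\to0$.
\end{lem}

\begin{proof}[Proof of Theorem~$\ref{main}$ $(3)$]
For $k\ne0$ and a local function $F$, let $Z=\sqrt N\Phi$. By Lemma~\ref{ngs} (1),
\begin{align}
\|Z-\zeta_k\|_p\le C_pL^{-1}\sqrt{\log N}\to0.\label{Zzeta}
\end{align}
Since $\nu[\zeta_k]=0$ and $\|\zeta_k\|_2^2=n(N-n)/(N(N-1))$, the variance of $Z$
tends to $\chi$. By (\ref{gradPhi}) and Lemma~\ref{ngs} (1),
\[
\E(Z)\to\tfrac12\langle c(\af^q+\partial F),\af^q+\partial F\rangle .
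\]
Taking the infimum over $F$ and $k$, we get $\limsup\gap_L\le\kappa$.

Suppose that $\gap_L\to\lambda<\kappa$ along a subsequence. Let $\phi$ be a
corresponding real eigenfunction with $\|\phi\|_2=1$. We prove (\ref{moments}) by
induction on $r$, which will contradict Lemma~\ref{compact}. The case $r=0$ holds
because $\nu[\phi]=0$.

Let $r\ge1$ and $\theta>0$. Let $Z_i=\sqrt N\Phi_i$ and $\omega^i$ be given by
Lemma~\ref{approx} for $k_i$. Put $V=Z_1\cdots Z_r$. Let $V_i$ and $V_{il}$ be the
same product with the indicated factors omitted. Define
\[
\Gamma_{il}=L^2\sum_bc_b\nabla_bZ_i\nabla_bZ_l,\qquad
\Gamma'_{il}=N^{-1/2}\sum_b\omega^i_b\nabla_bZ_l .
\]
By (\ref{gradPhi}), each of these has the form
$N^{-1}\sum_xu_x\tau_xh+O(L^{-1})$, with $h$ local and $|u_x|\le1$. By
Lemma~\ref{ngs} (1), each differs from a bounded sequence of constants by $o(1)$
in every $L^p$. The induction hypothesis and (\ref{Zzeta}) then give
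\begin{align}
\int\phi V_{il}\Gamma_{il}\,d\nu\to0,\qquad
\int\phi V_{il}\Gamma'_{il}\,d\nu\to0.\label{lower}
\end{align}

Since $\nabla_bZ_i=O(L^{-1}N^{-1/2})$, expanding the product gives
\[
\LL V=\sum_iV_i\LL Z_i+\sum_{i<l}V_{il}\Gamma_{il}+o(1)\quad\text{in }L^2(\nu).
\]
We integrate this against $\phi$, and use Lemma~\ref{approx}, (\ref{Zzeta}) and
(\ref{lower}). The result is
\begin{align}
\Bigl(\sum_i\kappa_{k_i}-\gap_L\Bigr)\int\phi V\,d\nu
=\sum_iN^{-1/2}\sum_b\int\omega_b^iV_i\phi\,d\nu+o(1).\label{eigen}
\end{align}
Both $\omega^i_b$ and $\nabla_bV_i$ change sign under $\eta\mapsto\eta^b$. Hence
\[
\int\omega_b^iV_i\phi\,d\nu=-\frac12\int\omega^i_bV_i\nabla_b\phi\,d\nu
-\frac12\int\omega^i_b\phi\nabla_bV_i\,d\nu .
\]
We have $N^{-1/2}\sum_b\omega_b^i\nabla_bV_i=\sum_{l\ne i}V_{il}\Gamma'_{il}+o(1)$
in $L^2(\nu)$. So, by (\ref{lower}), the second terms contribute $o(1)$ to
(\ref{eigen}). By the Schwarz inequality, the first terms contribute at most
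\[
\Bigl(\frac{\E(\phi)}{2c_-}\Bigr)^{1/2}\sum_i
\Bigl(\int|V_i|^2\frac1{NL^2}\sum_b|\omega^i_b|^2d\nu\Bigr)^{1/2}.
\]
The function $(NL^2)^{-1}\sum_b|\omega_b^i|^2$ converges in every $L^p$ to a
constant which is at most $\theta^2$. By (\ref{Zzeta}), $\limsup\|V_i\|_2$ is
bounded independently of $\theta$. Since $\sum_i\kappa_{k_i}\ge\kappa$, we obtain
\[
(\kappa-\lambda)\limsup\Bigl|\int\phi\,\zeta_{k_1}\cdots\zeta_{k_r}d\nu\Bigr|
\le C_r\theta ,
\]
where $C_r$ does not depend on $\theta$. Letting $\theta\to0$ proves
(\ref{moments}).
\end{proof}

\section{Appendix}

Here we prove Lemma~\ref{compact}. We use the classical decomposition of functions
on $\Omega$ (\cite{ds}, \cite{fm}). Write $\eta_A=\prod_{x\in A}\eta_x$. Call a
function $u$ on the $r$-point subsets of $\Lambda$ \emph{harmonic} if
$\sum_{x\notin B}u(B\cup\{x\})=0$ whenever $|B|=r-1$. Let $W_r$ be the space of
functions $\sum_{|A|=r}u(A)\eta_A$ with $u$ harmonic. Let $\phi^{x,y}$ denote
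$\phi$ composed with the exchange of $\eta_x$ and $\eta_y$. The following hold.
\begin{itemize}
\item[(i)] $L^2(\nu)$ is the orthogonal sum of the spaces $W_r$,
$0\le r\le\min(n,N-n)$. Each $W_r$ is invariant under permutations of the sites.
Polynomials in $\eta$ of degree at most $r$ lie in $W_0\oplus\cdots\oplus W_r$.
\item[(ii)] If $u$ is harmonic and $v$ is any function on the $r$-point subsets,
then
\[
\int\Bigl(\sum_Au(A)\eta_A\Bigr)\Bigl(\sum_Av(A)\eta_A\Bigr)d\nu
=b_r\sum_Au(A)v(A),\qquad
b_r=\frac{(n)_r(N-n)_r}{(N)_{2r}},
\]
where $(n)_r$ is the falling factorial. In particular, $b_r\to\chi^r$.
\item[(iii)] For $\phi\in W_r$, we have
$\sum_{x,y}\|\phi^{x,y}-\phi\|_2^2=4r(N-r+1)\|\phi\|_2^2$.
\end{itemize}
In (ii), the case of general $v$ follows from the harmonic case, because the part
of $v$ orthogonal to the harmonic functions gives a polynomial of lower degree on
$\Omega$.

\begin{proof}[Proof of Lemma~$\ref{compact}$]
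The exchange of $x$ and $x+y$ is a product of at most $2|y|_1$ exchanges along
bonds. We choose these in a translation invariant way. The Schwarz inequality
gives
\begin{align}
\sum_x\|\phi^{x,x+y}-\phi\|_2^2\le C|y|_1^2L^{-2}\E(\phi).\label{moving}
\end{align}
Write $\phi=\sum_r\phi_r$ with $\phi_r\in W_r$. We average (\ref{moving}) over
$y\in\Lambda$ and use (iii), obtaining $\sum_rr\|\phi_r\|_2^2\le C$. So it suffices
to prove $\|\phi_r\|_2\to0$ for each $r$. We use induction. The case $r=0$ is part
of (\ref{moments}).

Let $r\ge1$. We regard the coefficients of $\phi_r$ as a symmetric function $u$ on
$\Lambda^r$, equal to $0$ when two coordinates coincide. By (ii),
$\|u\|_{\ell^2}^2=r!\,b_r^{-1}\|\phi_r\|_2^2$. Put
\[
\hat u(k_1,\ldots,k_r)=N^{-r/2}\sum_{x\in\Lambda^r}u(x)\prod_iG_{k_i}(x_i).
\]
If some $k_i$ is $0$, then $\hat u=0$ by harmonicity. Otherwise, (i) and (ii) give
\[
b_r\hat u(k_1,\ldots,k_r)=\int\phi_r\,\zeta_{k_1}\cdots\zeta_{k_r}d\nu
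=\int\Bigl(\phi-\sum_{r'<r}\phi_{r'}\Bigr)\zeta_{k_1}\cdots\zeta_{k_r}d\nu .
\]
This tends to $0$ by (\ref{moments}) and the induction hypothesis. Thus each fixed
Fourier coefficient of $u$ tends to $0$.

It remains to bound the high frequencies. Let $M,\ell,Q$ be as in the proof of
Proposition~\ref{potential}, with $M$ now arbitrary. Consider
\[
I=\ell^{-d}\sum_{y\in Q}\sum_{x\in\Lambda^r}|u(x_1+y,x_2,\ldots,x_r)-u(x)|^2 .
\]
By (i), (ii) and (\ref{moving}), the terms in which both arguments have distinct
coordinates contribute at most $C_rM^{-2}$. For a given argument with distinct
coordinates, there are at most $r$ values of $y$ for which the other argument has
a coincidence. So the remaining terms contribute at most
$2r\ell^{-d}\|u\|_{\ell^2}^2=o(1)$.

By (\ref{wk}), averaging over $y\in Q$ is a Fourier multiplier of modulus at most
$1/2$ on $\{|k_1|_\infty\ge M\}$. Jensen's inequality and Parseval's identity give
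\[
\sum_{|k_1|_\infty\ge M}|\hat u|^2\le4I\le4C_rM^{-2}+o(1).
\]
By symmetry, the same bound holds for each $k_i$. Hence
$\limsup\|u\|_{\ell^2}^2\le4rC_rM^{-2}$. Letting $M\to\infty$ completes the proof.
\end{proof}

\end{document}
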